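# Short sums of trace functions over function fields: arbitrary slopes at infinity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sawin and Shusterman obtained nearly square-root cancellation in short sums of trace functions over $\mathbb F_q[T]$, for $q$ large, when the slopes at infinity are at most $1$. We treat arbitrary slopes. Suppose that the characteristic exceeds the complexity of the sheaves and that $q$ is large. We show that a trace function modulo a squarefree $g$, without polynomial phase, has a power saving on every interval of length $X\in[|g|^\varepsilon,|g|]$, with an exponent independent of $\varepsilon$. If the characteristic is large and no slope is an integer $\ge2$, the bound is $X^{3/4}|g|^\varepsilon$, and the exponent $3/4$ is optimal.

## Introduction

The completion method gives cancellation in sums of a trace function over intervals longer than the square root of the modulus [FKMRRS]. For shorter intervals, the classical methods need either a special function, such as a Dirichlet character, or a modulus with many factors. Over $\mathbb F_q[T]$, with $q$ fixed and large, Sawin and Shusterman [SS1], [SS2] reach intervals whose length is an arbitrarily small power of the modulus. Their most general result [SS2, Theorem 1.3] requires the slopes at infinity to be at most $1$. They single this out as their most restrictive hypothesis and as an apparent limit of their method.

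The hypothesis excludes Birch sums, Kloosterman sums $\mathrm{Kl}_2(Q(f))$ with $\deg Q\ge3$, and characters twisted by nonlinear phases. It cannot simply be deleted, because $e(f^2/g)$ is constant on short intervals. Weyl differencing does not restore it in higher rank: if $\mathcal F$ is the sheaf of Birch sums, $\mathcal F(x+a)\otimes\mathcal F(x)^\vee$ still has the slope $3/2$. This leaves the question of whether polynomial phases are the only obstruction to cancellation.

Theorem 2.2.1 shows that they are, once the characteristic exceeds the complexity of the sheaves and $q$ is large. The modulus may be prime, and neither condition depends on its degree. When no slope is an integer $\ge2$, Theorem 2.2.2 gives the exponent $3/4$, which is attained by Birch sums.

We reduce Theorem 2.2.1 to a statement about nearby cycles at infinity, where the sheaf breaks up into exponential branches. Each branch is compared with a very small translate of itself. Either a nontrivial additive character appears and the nearby cycles vanish, or the branch is a product of factors involving a few jets of the polynomial, and the Künneth formula applies.

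Several ingredients have precedents. Comparison with a small translate is the construction of Abbes and Saito [AS]. Lemma 3.3.2 is a several-variable version of the computation made in [Te, §4.3] for the exponential factors of a connection. Artin's affine theorem was applied to short sums in [SS1], and the deformation and Fourier arguments that open 4.3 come from [SS2]. For integer exponents, critical loci like those of Appendix A are bounded in [Sa] and [HL], and differentiation along a singular locus is used in [KLP]. Appendix B uses the specialization method of [WZ].

## 1. Notations

**1.1.** Let $\mathbb F_q$ have characteristic $p$ and algebraic closure $k$. Fix a prime $\ell\ne p$ and identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$. Sheaves are constructible $\overline{\mathbb Q}_\ell$-sheaves, and $\mathcal F(\varphi)$ is the pullback of $\mathcal F$ by a function $\varphi$. We write $\mathcal L_\psi$ for the Artin–Schreier sheaf of a nontrivial character $\psi$ of $\mathbb F_p$, and $\mathcal L_\chi$ for a tame rank one sheaf on $\mathbb G_m$. A complex lies in ${}^pD^{\le n}$ if its $a$-th cohomology sheaf has support of dimension $\le n-a$ for all $a$.

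**1.2.** Put $|f|=q^{\deg f}$. For $\alpha=\sum\alpha_jT^j\in\mathbb F_q((1/T))$, put $e(\alpha)=\psi(\mathrm{Tr}_{\mathbb F_q/\mathbb F_p}\alpha_{-1})$. Let $V_L=H^0(\mathbb P^1_k,\mathcal O(L))$ be the space of polynomials in $T$ of degree $\le L$. Zeros and common divisors of its elements are counted on $\mathbb P^1$.

**1.3.** For a sheaf $\mathcal F$ on $\mathbb A^1_k$, put
$$\operatorname{cond}\mathcal F=\operatorname{Sw}_\infty\mathcal F+\sum_{x\in k}\big(\operatorname{rk}\mathcal F-\dim\mathcal F_x+\operatorname{Sw}_x\mathcal F\big).$$
Slopes always mean slopes at $\infty$. **We fix integers $1\le r,d\le C<p$.** We call $\mathcal F$ *admissible* if it has no finitely supported sections, its rank is $\le r$, its slopes are $\le d$, and its complexity $\operatorname{rk}\mathcal F+\operatorname{cond}\mathcal F$ is $\le C$. One can always take $r=d=C$.

We say that $\mathcal F$ is *without polynomial phase* if no Jordan–Hölder constituent of its generic monodromy representation has the form $\mathcal L_\psi(P)$ with $P\in k[x]$, the case $P=0$ included. Then $H^2_c(\mathbb A^1,\mathcal F\otimes\mathcal L_\psi(P))=0$ for all $P$. For sheaves over a finite field, these notions refer to the base change to $k$.

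## 2. Short sums of trace functions

### 2.1. The geometric setting

Let $g\in\mathbb F_q[T]$ be monic and squarefree of degree $m$. For each prime $\pi\mid g$, let $\mathcal F_\pi$ be an admissible sheaf on the affine line over $\mathbb F_q[T]/(\pi)$, mixed of weights $\le0$, with trace function $t_\pi$. For $1\le n\le m$, put
$$t(f)=\prod_{\pi\mid g}t_\pi(f\bmod\pi),\qquad X=q^n,\qquad S=\sum_{|f|<X}t(f).$$

Let $z_1,\dots,z_m\in k$ be the roots of $g$. A root $z_i$ of $\pi$ embeds $\mathbb F_q[T]/(\pi)$ in $k$, and we let $\mathcal F_i$ be the resulting base change of $\mathcal F_\pi$. Put $N=n-1$. On the $n$-dimensional affine space $V=V_N$, consider
$$K=\bigotimes_{i=1}^m\mathcal F_i(f(z_i)).$$
Tensor induction along the extensions $\mathbb F_q[T]/(\pi)$ of $\mathbb F_q$ descends $K$ to a sheaf over $\mathbb F_q$, mixed of weights $\le0$, with trace function $t$; see [SS1]. The trace formula and [De2] give
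$$|S|\le\sum_aq^{a/2}\dim H^a_c(V,K).\tag{2.1.1}$$
The following bound is proved in Appendix B.

**Proposition 2.1.2.** *One has $\sum_a\dim H_c^a(V,K)\le2(4C)^m$.*

### 2.2. Statement of the theorems

**Theorem 2.2.1.** *Let $g_1$ be the product of the primes $\pi\mid g$ for which $\mathcal F_\pi$ is without polynomial phase, and let*
$$h=\min\Big(\deg g_1,\ \Big\lfloor\frac n{2d^2+8r}\Big\rfloor\Big).$$
*Then $H^a_c(V,K)=0$ for $a>2n-h$, and $|S|\le2(4C)^mq^{\,n-h/2}$.*

**Theorem 2.2.2.** *Suppose that every $\mathcal F_\pi$ is without polynomial phase and has no integer slope $\ge2$. Then $H^a_c(V,K)=0$ for $a>\frac{3n+1}2+\frac{rm}{2p}$, and*
$$|S|\le2q^{1/4}\,X^{3/4}\,|g|^{\frac r{4p}+\log_q(4C)}.$$

**Corollary 2.2.3.** *Suppose that every $\mathcal F_\pi$ is without polynomial phase. Let $0<\varepsilon\le1$, $q\ge(4C)^{120C^3/\varepsilon}$ and $|g|^\varepsilon\le X\le|g|$. For all $f_0\in\mathbb F_q[T]$ and all $P\in\mathbb F_q((1/T))[x]$ of degree $<C$,*
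$$\Big|\sum_{|f|<X}t(f_0+f)\,e(P(f))\Big|\le2q^{1/2}X^{1-1/(40C^2)}.$$

*Proof.* Translating the sheaves, we may take $f_0=0$. Choose a prime $\pi'$ of degree $Cm+1$. Every additive character of the group of polynomials of degree $\le Cm$ has the form $v\mapsto e(av/\pi')$. So for $|f|<X$, the function $e(P(f))$ is a constant of modulus $1$ times $e(Q(f)/\pi')$, for some $Q$ of degree $<C$.

Apply Theorem 2.2.1 with $r=d=C$ to the modulus $g\pi'$, whose degree is at most $3Cm$. Here $h\ge n/(10C^2)-1$, so the sum is at most $2q^{1/2}(4C)^{3Cm}X^{1-1/(20C^2)}$. The hypotheses give $(4C)^{3Cm}\le X^{1/(40C^2)}$. ∎

**2.3.** Suppose that $g$ is prime and that $Q$ is a polynomial modulo $g$ of degree $j$, with $3\le j<p$. The function
$$t(f)=-|g|^{-1/2}\sum_{x\bmod g}e\Big(\frac{Q(x)+fx}g\Big)$$
comes from the Fourier transform of a rank one sheaf. This transform is lisse and irreducible of rank $j-1$, with all slopes equal to $j/(j-1)$ [La]. Theorem 2.2.2 gives $S\ll_qX^{3/4}|g|^\varepsilon$ as soon as $p$ is large in terms of $j$ and $\varepsilon$.

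**2.4.** The exponent $3/4$ cannot be lowered. Take $Q=x^3$ in 2.3, with $n$ odd and $m=(3n+1)/2$. By orthogonality,
$$S=-q^{n-m/2}\sum_{\deg x<m-n}e(x^3/g).$$
Every term equals $1$, since $\deg(x^3/g)\le-2$. Hence $|S|=q^{m/2}=q^{1/4}X^{3/4}$, for every $q$ and arbitrarily large $n$. In particular, the bound $X^{1/2}|g|^\varepsilon$ of [SS2] does not extend to sheaves without polynomial phase and with slopes $>1$.

We do not know whether the exponent $3/4$ remains valid when integer slopes $\ge2$ are allowed. We make no claim for $p\le C$.

## 3. Some lemmas on nearby cycles

### 3.1. Generalities

For a function $\theta:Y\to\mathbb A^1$ and a sheaf $G$ on $Y$, let $\Psi_\theta G$ be the full nearby cycles complex on $\theta^{-1}(0)$. We use the following facts from [De1] and [Il, §4].

* **(a)** The functor $\Psi_\theta$ commutes with smooth pullback, proper direct image, tensor product with a lisse sheaf on $Y$, and extension of the algebraically closed ground field. The underlying complex is unchanged by a base change $\theta=\tau^M$ or a twist by $\mathcal L_\chi(\theta)$. Its restriction to a closed subset depends only on $G$ over a pro-étale neighbourhood of that subset.
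* **(b)** If $\dim Y\le n+1$, then $\Psi_\theta G\in{}^pD^{\le n}$.
* **(c)** The functor $\Psi_\theta$ commutes with external products over $\mathbb A^1$ (Gabber's Künneth formula).
* **(d)** If $Y=Y_0\times\mathbb A^1$ and $G$ is pulled back from $Y_0$, then $\Psi_\theta G=G|_{\theta=0}$.
* **(e)** If $j$ is the inclusion of $\{\theta\ne0\}$, then $(Rj_*j^*G)|_{\theta=0}$ is the complex of derived inertia invariants of $\Psi_\theta G$. Inertia has $\ell$-cohomological dimension $1$.

**Lemma 3.1.1.** *Let $Y$ be an affine space, $\mathcal K\in{}^pD^{\le h+\dim Y}(\mathbb A^h\times Y)$, and $\mathcal F$ a sheaf on $\mathbb A^h$. If $y$ is a geometric point over a point of codimension $\gamma$ of $Y$, then $R\Gamma_c(\mathbb A^h,\mathcal F\otimes\mathcal K|_{\mathbb A^h\times y})$ lies in degrees $\le\gamma+2h$.*

*Proof.* The fibre over $y$ of the support of $\mathcal H^a\mathcal K$ has dimension $\delta\le\min(h,h+\gamma-a)$. So $a+2\delta\le\gamma+2h$. ∎

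### 3.2. Branches at infinity

Put $M=r!$, which is prime to $p$. Let $\mathcal S$ be the set of numbers $A/B\le d$, where $A$ and $B$ are integers with $1\le A<p$ and $1\le B\le r$. For $s\in\mathcal S$, the number $Ms$ is a positive integer and $s\not\equiv0\bmod p$.

**Lemma 3.2.1.** *Let $\mathcal F$ be admissible. On the punctured henselization at $y=\infty$, the sheaf $\mathcal F(y^M)$ is a successive extension of sheaves*
$$\mathcal L_\chi(y)\otimes\mathcal L_\psi\Big(\sum_{s\in\mathcal S}\kappa_sy^{Ms}\Big),\qquad\kappa_s\in k.$$
*In each of them, the largest $s$ with $\kappa_s\ne0$, if there is one, is a slope of $\mathcal F$.*

*Proof.* Let $\rho$ be an irreducible constituent of the inertia representation of $\mathcal F$ at $\infty$. Its dimension $B\le r$ and its Swan conductor $A$ are both $<p$. Wild inertia acts through a finite $p$-group, hence by a sum of characters. Each of these extends to its stabilizer, whose tame quotient is procyclic of order prime to $p$.

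By Clifford theory, $\rho$ is therefore induced from a character of the Galois group of $k((x^{-1/B}))$, of Swan conductor $A$. A character whose order on wild inertia is at least $p^2$ has Swan conductor at least $p$. So our character is tame, or is a tame character times the Artin–Schreier character of a polynomial of degree $A$ in $x^{1/B}$. Restricting to $k((x^{-1/M}))$ gives the lemma. ∎

Both theorems use the following local model. Let $U\subset V$ be a linear subspace, let $I'\subset\{1,\dots,m\}$, and let $\lambda_i$ $(i\in I')$ be linear forms on a vector space $\Xi$. On $Y=U\times\Xi\times\mathbb A^1$, with coordinates $(u,\xi,\tau)$, put
$$v_i=u(z_i)+\tau^M\lambda_i(\xi),\qquad G=\bigotimes_{i\in I'}\mathcal F_i(\tau^{-M}v_i).$$
Such sheaves are extended by zero across $\tau=0$. The function $\theta$ will be either $\tau$, or $\xi$ when $\Xi=\mathbb A^1$.

Fix a geometric point $u_0$ of $U$, extending the ground field so that it is rational. Put
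$$I_0=\{i\in I':u_0(z_i)=0\},\qquad I=I'\setminus I_0.$$
Let $Y'\to Y$ be the étale map obtained by inverting the $v_i$ for $i\in I$ and adjoining roots $y_i=v_i^{1/M}$. Write $v_i^s=y_i^{Ms}$. A choice of roots of the $u_0(z_i)$ lifts $\{u_0\}\times\Xi\times\{0\}$ to $Y'$.

By Lemma 3.2.1, on a pro-étale neighbourhood of $\{\tau=0\}$ in $Y'$, the sheaf $G$ is a successive extension of its *branches*
$$G_\kappa=\bigotimes_{i\in I_0}\mathcal F_i(\tau^{-M}v_i)\otimes\bigotimes_{i\in I}\mathcal L_{\chi_i}(y_i/\tau)\otimes\mathcal L_\psi\Big(\sum_{s\in\mathcal S}\tau^{-Ms}\sum_{i\in I}\kappa_{i,s}v_i^s\Big),$$
where $\kappa_{i,s}\in k$. Hence, along $\{\tau=\theta=0\}$, the complex $\Psi_\theta G$ is a successive extension of the $\Psi_\theta G_\kappa$.

### 3.3. Some vanishing criteria

**Lemma 3.3.1.** *Let $G$ be a sheaf on a variety $Y'$ with a function $\theta$. Let $a_0,a_1:Y''\to Y'$ be smooth maps with $\theta a_0=\theta a_1$ and $a_1^*G\simeq a_0^*G\otimes\mathcal L$, where $\mathcal L$ is lisse of rank one on $Y''$. Suppose that $a_0$ and $a_1$ contract a line $\mathbb A^1\subset Y''$ to the same point $y\in\theta^{-1}(0)$, and that $\mathcal L$ is nonconstant on this line. Then $(\Psi_\theta G)_y=0$.*

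*Proof.* By (a), $a_1^*\Psi_\theta G\simeq a_0^*\Psi_\theta G\otimes\mathcal L$. On the line, the constant sheaf with stalk $\mathcal H^a(\Psi_\theta G)_y$ is thus isomorphic to its twist by $\mathcal L$. So it is zero. ∎

**Lemma 3.3.2.** *In the setting of 3.2, let $s\in\mathcal S$, and let $w\in U$ vanish at $z_i$ for all $i\in I_0$. Assume that*
$$\sum_{i\in I}\kappa_{i,s}\,u_0(z_i)^{s-1}w(z_i)\ne0.$$
*Assume also that for each $s'>s$, either all the $\kappa_{i,s'}$ vanish, or $s'$ is an integer and $\sum_i\kappa_{i,s'}v_i^{s'}$ is invariant under translation of $u$ by multiples of $w$. Then $\Psi_\theta G_\kappa$ vanishes at every point $(u_0,\xi,0)$ of $\theta^{-1}(0)$.*

*Proof.* Over $Y'\times\mathbb A^1$, with last coordinate $\mu$, adjoin elements $y_i'$ satisfying
$$y_i'^M=v_i+\mu\tau^{Ms}w(z_i)\qquad(i\in I).$$
Let $Y''$ be the open set where the $y'_i$ and the $E_i=\sum_{j=0}^{M-1}y_i'^{\,j}y_i^{M-1-j}$ are invertible. Let $a_0$ be the projection to $Y'$, and let $a_1$ be the map with coordinates $(u+\mu\tau^{Ms}w,\xi,\tau,y_i')$. Both maps are smooth, and they preserve $\theta$ and the $v_i$ for $i\in I_0$.

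The terms with $s'>s$ are unchanged by $a_1$. So $a_1^*G_\kappa\simeq a_0^*G_\kappa\otimes\mathcal L$, where
$$\mathcal L=\bigotimes_{i\in I}\mathcal L_{\chi_i}(y_i'/y_i)\otimes\mathcal L_\psi(\omega),\qquad\omega=\sum_{s'\le s}\tau^{-Ms'}\sum_{i\in I}\kappa_{i,s'}\big(y_i'^{Ms'}-y_i^{Ms'}\big).$$
Since $y_i'-y_i=\mu\tau^{Ms}w(z_i)/E_i$, the function $\omega$ is regular on $Y''$. On $\tau=0$ we have $y_i'=y_i$ and
$$\omega=s\mu\sum_{i\in I}\kappa_{i,s}\,v_i^{s-1}w(z_i).$$
Lemma 3.3.1 applies to the $\mu$-line over $(u_0,\xi,0)$. ∎

**Lemma 3.3.3.** *Let $\mathcal F$ be without polynomial phase, let $Y$ be a vector space over $k$, and let $P(x,y)$ be a polynomial of degree $<p$ on $\mathbb A^1\times Y$. Put $\Psi=\Psi_\tau\mathcal L_\psi(P(x,\tau^{-M}y))$. If $y$ is a geometric point over a point of codimension $\gamma$ of $Y$, then $R\Gamma_c(\mathbb A^1,\mathcal F\otimes\Psi|_{\mathbb A^1\times y})$ lies in degrees $\le2\gamma+1$.*

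*Proof.* For $\gamma\ge1$ this follows from (b) and Lemma 3.1.1. Let $\gamma=0$, and write $P=\sum P_j$ with $P_j$ homogeneous of degree $j$ in $y$.

Suppose first that no $P_j$ with $j>0$ involves $x$. Then $\Psi=\mathcal L_\psi(P_0(x))\boxtimes\Psi'$, and the generic stalk of $\Psi'$ lies in degree $0$. The claim follows from $H^2_c(\mathbb A^1,\mathcal F\otimes\mathcal L_\psi(P_0))=0$.

Otherwise, let $j>0$ be maximal such that $P_j$ involves $x$. Then $\partial_xP_j\ne0$, since $\deg P<p$. The substitution $x\mapsto x+\mu\tau^{Mj}$ changes the phase by a regular function that equals $\mu\,\partial_xP_j$ on $\tau=0$. By Lemma 3.3.1, $\Psi$ is supported on $\partial_xP_j=0$. So $\Psi|_{\mathbb A^1\times y}$ has finite support, and it lies in degrees $\le1$ by (b). ∎

### 3.4. Critical cones

The next two lemmas describe the points where Lemma 3.3.2 does not apply. They are purely algebraic and are proved in Appendix A.

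Here $N\ge0$ is arbitrary. Let $Z\subset V_N$ be a nonzero irreducible closed cone of codimension $c$, with generic point $u\in V_N\otimes k(Z)$. Put $u_i=u(z_i)$ and $I=\{i:u_i\ne0\}$, and choose $M$-th roots of the $u_i$.

**Lemma 3.4.1.** *Let $s\in\mathcal S\setminus\mathbb Z$ with $s>1$, and let $(a_i)\in k^I$ be nonzero. If $\sum_ia_iu_i^{s-1}w(z_i)=0$ for all $w\in V_N$, then*
$$\dim Z\le\frac N2+1+\frac{rm}{2p}.$$

**Lemma 3.4.2.** *Suppose that $c\ge1$ and $N\ge(d^2+4r)c$. There are $\beta\le c$ and a nonzero $b_0\in V_\beta$, vanishing at $z_i$ for all $i\notin I$, with the following property. Given $(\kappa_{i,s})\in k^{I\times\mathcal S}$, put $\alpha_s(v)=\sum_i\kappa_{i,s}v(z_i)$. Then one of the following holds.*

1. *There are $s\in\mathcal S$ and $w\in b_0V_{N-\beta}$ with $\sum_i\kappa_{i,s}u_i^{s-1}w(z_i)\ne0$, such that for each $s'>s$, either all the $\kappa_{i,s'}$ vanish, or $s'$ is an integer and $\alpha_{s'}(wV_{(s'-1)N})=0$.*
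2. *One has $\kappa_{i,s}=0$ for all $s\notin\mathbb Z$, and $\alpha_s(b_0^{d^2}V_{sN-d^2\beta})=0$ for $s=1,\dots,d$.*

## 4. Proof of the theorems

By (2.1.1) and Proposition 2.1.2, it suffices to prove the two vanishing statements.

### 4.1. Reduction to nearby cycles at infinity

We begin with Theorem 2.2.1, where we may assume $h\ge1$. Choose a set $J$ of $h$ indices $j$ for which $\mathcal F_j$ is without polynomial phase. The evaluation map $\rho:V\to\mathbb A^J$ is surjective. Let $U$ be its kernel and $\iota$ a linear section, so that $V\simeq\mathbb A^J\times U$. Write
$$K=\mathcal F_J\otimes K',\qquad\mathcal F_J=\boxtimes_{j\in J}\mathcal F_j,\qquad K'=\bigotimes_{i\notin J}\mathcal F_i(f(z_i)).$$

Use the model of 3.2 with $I'$ the complement of $J$, $\Xi=\mathbb A^J$, $\lambda_i(x)=\iota(x)(z_i)$ and $\theta=\tau$. Then $G$ is the pullback of $K'$ by $f=\iota(x)+\tau^{-M}u$. We prove the following in 4.2.

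**Proposition 4.1.1.** *Let $Z\subset U$ be a nonzero irreducible closed cone of codimension $\gamma$ in $U$, with geometric generic point $u_0$. Then $R\Gamma_c(\mathbb A^J,\mathcal F_J\otimes\Psi_\tau G|_{u=u_0})$ lies in degrees $\le2\gamma+h$.*

To deduce the theorem, let $\mathbb P(U)$ be the space of lines in $U$. Embed $V$ in $\overline V=\mathbb A^J\times\mathbb P(U\oplus k)$ by the open immersion $j$. Let $\mathcal B$ be the restriction of $Rj_*K'$ to the boundary $\mathbb A^J\times\mathbb P(U)$. Tensor the triangle $j_!K'\to Rj_*K'\to\mathcal B$ with $\mathcal F_J$. Since $\overline V\to\mathbb A^J$ is proper, the projection formula gives a triangle
$$R\Gamma_c(V,K)\to R\Gamma_c(\mathbb A^J,\mathcal F_J\otimes R\rho_*K')\to R\Gamma(\mathbb P(U),\Theta),$$
where $\Theta$ is the direct image with compact supports of $\mathcal F_J\otimes\mathcal B$ on $\mathbb P(U)$.

As $\rho$ is affine, Artin's theorem [BBD, 4.1.1] gives $R\rho_*K'\in{}^pD^{\le n}$. The support of $R^a\rho_*K'$ thus has dimension $\le\min(h,n-a)$. So the middle term lies in degrees $\le n+h$, and $n+h\le2n-h$.

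The map $(x,u,\tau')\mapsto(x,[u:\tau'])$ is smooth on $u\ne0$. By (a) and (e), the pullback of $\mathcal B$ is the complex of derived inertia invariants of $\Psi_\tau G$. Proposition 4.1.1 then shows that the stalk of $\Theta$ at any point of codimension $\gamma$ lies in degrees $\le2\gamma+h+1$. Hence the third term lies in degrees at most
$$2\dim\mathbb P(U)+h+1=2n-h-1.$$
Therefore $H^a_c(V,K)=0$ for $a>2n-h$.

### 4.2. Computation on a branch

We prove Proposition 4.1.1. For $\gamma\ge h$, it follows from (b) and Lemma 3.1.1. Suppose $\gamma<h$. The codimension of $Z$ in $V$ is $c=h+\gamma\le2h-1$, and
$$N\ge2h(d^2+4r)-1\ge(d^2+4r)c.$$
So Lemma 3.4.2 applies, and $b_0$ vanishes at $z_i$ for all $i\in J\cup I_0$. It suffices to prove the bound for each branch $G_\kappa$.

In case 1 of the lemma, $w$ lies in $U$ and vanishes at $z_i$ for $i\in I_0$. We have $v_i=v(z_i)$ with $v=u+\tau^M\iota(x)\in V$. The relation $\alpha_{s'}(wV_{(s'-1)N})=0$ makes $\alpha_{s'}(v^{s'})$ invariant under translation along $w$. Lemma 3.3.2 gives $\Psi_\tau G_\kappa|_{u=u_0}=0$.

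Now consider case 2. The factors $\mathcal L_{\chi_i}(\tau)$ do not affect nearby cycles. The factors $\mathcal L_{\chi_i}(y_i)$ are lisse, and constant on $\{u=u_0,\ \tau=0\}$. We may thus replace $G_\kappa$ by the pullback of
$$\bigotimes_{i\in I_0}\mathcal F_i(f(z_i))\otimes\mathcal L_\psi(P(f)),\qquad P(f)=\sum_{s=1}^d\alpha_s(f^s).$$

Let $\Delta$ be the divisor of $b_0^{d^2}$ on $\mathbb P^1$. It has degree $\le N$, so $V_{sN}\to H^0(\Delta,\mathcal O(sN))$ is surjective for $s\ge1$. By hypothesis, $\alpha_s$ factors through this map. The target is a direct sum over the points of $\Delta$. So $P$ is a sum of polynomials of degree $\le d$, each involving only the restriction of $f$ to one connected component of $\Delta$.

Choose linear coordinates over $k$
$$V=Y_0\times\prod_{j\in J}(\mathbb A^1\times Y_j)$$
as follows. The pair $(x_j,\mathbf y_j)\in\mathbb A^1\times Y_j$ lists the Taylor coefficients of $f|_\Delta$ at $z_j$, with $x_j=f(z_j)$. The coordinate $\mathbf y_0\in Y_0$ includes the restrictions of $f$ to the other components of $\Delta$. Then $U=\{x=0\}$.

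We may take $\iota$ to be the section $\mathbf y=0$. Indeed, passing from one section $\iota$ to another $\iota'$ amounts to the automorphism $u\mapsto u+\tau^M(\iota-\iota')(x)$, which is the identity on $\tau=0$.

Our sheaf is now the external product, over the $\tau$-line, of a sheaf on $Y_0\times\mathbb A^1$ and of sheaves $\mathcal L_\psi(P_j(x_j,\tau^{-M}\mathbf y_j))$. By (c), its nearby cycles are an external product $\Psi_0\boxtimes(\boxtimes_j\Psi_j)$. Writing $u_0=(\mathbf y_0,(\mathbf y_j)_j)$, the complex to be bounded is
$$(\Psi_0)_{\mathbf y_0}\otimes\bigotimes_{j\in J}R\Gamma_c\big(\mathbb A^1,\mathcal F_j\otimes\Psi_j|_{\mathbb A^1\times\mathbf y_j}\big).$$

Let $\gamma_0$ and $\gamma_j$ be the codimensions of the closures of the images of $Z$ in $Y_0$ and $Y_j$. Since $Z$ lies in the product of these closures, $\gamma_0+\sum_j\gamma_j\le\gamma$. The first factor lies in degrees $\le\gamma_0$ by (b). The factor indexed by $j$ lies in degrees $\le2\gamma_j+1$ by Lemma 3.3.3. The total degree is at most $2\gamma+h$. This proves Proposition 4.1.1 and Theorem 2.2.1. ∎

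### 4.3. The case where no slope is an integer $\ge2$

We now prove Theorem 2.2.2.

*A general translate of $V$.* Embed $V$ in $\mathbb A^m$ by evaluation. Let $\mathcal M$ be the direct image with compact supports of $\boxtimes_i\mathcal F_i$ on $\mathbb A^m/V$. The stalk of its Fourier transform at $\zeta\in V^\perp$ is
$$\Big(\bigotimes_iR\Gamma_c(\mathbb A^1,\mathcal F_i\otimes\mathcal L_\psi(\zeta_ix))\Big)[m-n],$$
which lies in degrees $\le n$. So the Fourier transform lies in ${}^pD^{\le m}$. The Fourier transform is a $t$-exact equivalence [La], so $\mathcal M\in{}^pD^{\le m}$. Hence $\mathcal M$ lies in degrees $\le n$ on a dense open subset of $\mathbb A^m/V$. Choose $\eta\in k^m$ above this open set.

On $\mathbb P(V\oplus k)\times\mathbb A^1$, let $\mathcal K$ be the extension by zero of $\bigotimes_i\mathcal F_i(f(z_i)+\xi\eta_i)$. Let $\Phi$ be the cone of $\mathcal K|_{\xi=0}\to\Psi_\xi\mathcal K$. By proper base change, the cohomology of $\Psi_\xi\mathcal K$ lies in degrees $\le n$. By (b), $\Phi\in{}^pD^{\le n}$. So if $\Phi$ is supported in dimension $\le\delta$, with $\delta\ge0$, then
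$$H^a_c(V,K)=0\quad\text{for }a>n+\delta+1.\tag{4.3.1}$$

A change of variable $f\mapsto f-\xi f_1$, with $f_1\in V$, extends to the projective space and is the identity on $\xi=0$. By interpolation, we can use it to arrange that $\eta_i=0$ for any $n$ prescribed indices.

*Points at finite distance.* Let $f\in V$, and suppose that $\mathcal F_i$ is singular at $f(z_i)$ for at most $n$ indices. Arrange $\eta_i=0$ for these. Near $(f,0)$, the sheaf $\mathcal K$ is then a lisse sheaf tensored with a pullback from $V$. So $\Phi_f=0$ by (d). Only finitely many $f\in V$ are left.

*Points at infinity.* Let $Z\subset V$ be the cone over an irreducible component of the closed support of $\Phi$ contained in $\mathbb P(V)$. Let $u_0$ be its geometric generic point. The set $I_0=\{i:u_0(z_i)=0\}$ has at most $N$ elements, and we arrange $\eta_i=0$ on it.

Use the model of 3.2 with $U=V$, $I'=\{1,\dots,m\}$, $\lambda_i(\xi)=\xi\eta_i$ and $\theta=\xi$. On $u\neq0$, the sheaf $G$ is the pullback of $\mathcal K$ by $(u,\xi,\tau)\mapsto([u:\tau^M],\xi)$. This is a finite flat map followed by a smooth one. A sheaf is a direct factor of the direct image of its pullback under a finite flat map. By (a), some branch therefore has $\Psi_\xi G_\kappa\ne0$ at $(u_0,0,0)$.

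Suppose that $\kappa_{i,s}=0$ for all $s>1$. Étale locally, $y_i$ is congruent modulo $\tau^M$ to a root of $u(z_i)$. So the phase of $G_\kappa$ differs from its value at $\xi=0$ by a regular function, and $G_\kappa$ is a lisse twist of a sheaf independent of $\xi$. By (d), its nearby cycles at $(u_0,0,0)$ equal its stalk, which is zero. This is a contradiction.

Thus the largest $s$ with some $\kappa_{i,s}\ne0$ exceeds $1$. It is a slope by Lemma 3.2.1, so it is not an integer. Put $H=\prod_{i\in I_0}(T-z_i)$ and $N'=N-|I_0|$. Lemma 3.3.2 forces
$$\sum_{i\in I}\kappa_{i,s}u_0(z_i)^{s-1}w(z_i)=0\qquad\text{for all }w\in HV_{N'}.$$
Apply Lemma 3.4.1 to the cone $H^{-1}Z\subset V_{N'}$, with $a_i=\kappa_{i,s}H(z_i)^s$ for $i\in I$ and $a_i=0$ otherwise. We obtain
$$\dim Z\le\frac{n+1}2+\frac{rm}{2p}.$$
So (4.3.1) holds with $\delta+1=\frac{n+1}2+\frac{rm}{2p}$. This proves Theorem 2.2.2. ∎

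## Appendix A. Proof of Lemmas 3.4.1 and 3.4.2

### A.1. Differentiating a relation

Put $E=k(Z)$ and
$$W=\{\partial u:\partial\in\operatorname{Der}_k(E)\}\subset V_N\otimes E.$$
Since $k$ is perfect, $W$ has codimension $c$. Let $b\in V_\beta\otimes E$ be the greatest common divisor of $W$, so that $\beta\le c$, and put $b_i=b(z_i)$.

The Euler derivation of the cone gives $u\in W$, so $b_i\ne0$ for $i\in I$. If $u_i=0$, then all of $W$ vanishes at $z_i$, so $b_i=0$. Let $b_0\in V_\beta$ be the value of $b$ at a general closed point of $Z$. Then $b_0\neq 0$, and $b_0(z_i)=0$ exactly when $i\notin I$.

We need the classical fact that, over $E$,
$$W\cdot V_L=b\,V_{N-\beta+L}\qquad\text{for }L\ge c-\beta.\tag{A.1.1}$$
To see it, note that the kernel of the surjection $b^{-1}W\otimes\mathcal O\to\mathcal O(N-\beta)$ has rank $N-c$, degree $\beta-N$ and no sections. It is therefore a sum of bundles $\mathcal O(-j)$ with $1\le j\le c-\beta+1$. Its twist by $\mathcal O(L)$ has no $H^1$, which gives (A.1.1).

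For $a\in k^I$, $\sigma\in\frac1M\mathbb Z$ and integers $e,D\ge0$, consider the relation
$$\mathcal R(a,\sigma,e,D):\qquad\sum_{i\in I}a_iu_i^\sigma b_i^e\,w(z_i)=0\quad\text{for all }w\in V_{D-e\beta}.$$
We call $D-e\beta$ its *length*. By linearity, the relation then holds for $w$ with coefficients in $E$.

**Lemma A.1.2.** *If $\mathcal R(a,\sigma,e,D)$ holds, has length $L\ge c$, and $\sigma\not\equiv0\bmod p$, then $\mathcal R(a,\sigma-1,e+2,D+N)$ holds. Its length is $L+N-2\beta$.*

*Proof.* Take $w=bw'$, where $w'\in V_{L-\beta}$ has coefficients in $k$. A derivation $\partial$ of $E$ extends to the separable extension generated by the $u_i^{1/M}$. Applying it gives
$$\sigma\sum_ia_iu_i^{\sigma-1}b_i^{e+1}(w'\partial u)(z_i)+(e+1)\sum_ia_iu_i^\sigma b_i^e\,(w'\partial b)(z_i)=0.$$
The second sum vanishes, because $w'\partial b\in V_L\otimes E$. By (A.1.1), the products $w'\partial u$ span $bV_{L+N-2\beta}$. ∎

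### A.2. Proof of Lemma 3.4.1

Since $\dim Z=N+1-c$, we may assume $N\ge2c$. We start from $\mathcal R(a,s-1,0,N)$. Lemma A.1.2 does not decrease the length, so we can apply it until the exponent becomes $0$ modulo $p$.

Write $s-1=A/B$ with $0<A<p$ and $B\le r$. Let $j\ge0$ be minimal with $p\mid jB-A$. We have $jB-A>-p$, and $jB-A\ne0$ because $s\notin\mathbb Z$. Thus $j>p/r$.

After $j$ steps we obtain a relation of length at least $j(N-2c)$. If this length were $\ge m$, interpolation would give $a=0$. So $N-2c<rm/p$, which is the required bound. ∎

### A.3. Non-integer exponents in fixed characteristic

To go past the exponents divisible by $p$, we extract $p$-th roots.

**Lemma A.3.1.** *Let $s\in\mathcal S\setminus\mathbb Z$ and $r(3c+1)\le L\le N$. If $\mathcal R(a,s-1,0,L)$ holds, then $a=0$.*

*Proof.* Suppose that $\mathcal R(a,\sigma,e,D)$ holds with $\sigma\equiv0\bmod p$ and $e\le2p$. Define $D'$ by $D'+1=\lfloor(D+1)/p\rfloor$. Then for each $0\le l<p$ we have
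$$\mathcal R\big(((a_iz_i^l)^{1/p})_i,\ \sigma/p,\ 2,\ D'\big).\tag{A.3.2}$$
Indeed, for $w\in V_{D'-2\beta}$, the $p$-th power of the new sum is the old sum for the polynomial $T^lb^{2p-e}w^p$. That polynomial has degree at most $l+pD'-e\beta\le D-e\beta$.

Starting from $\mathcal R(a,s-1,0,L)$, apply Lemma A.1.2 when $\sigma\not\equiv0\bmod p$, and (A.3.2) otherwise. We check that this can be continued indefinitely.

* At most $p-1$ differentiations occur in a row, so $e\le2p$ throughout.
* The inequality $D+1\ge\lfloor-\sigma L\rfloor$ holds at the start, and both operations preserve it.
* The exponent $\sigma$ is never an integer. It keeps the form $A/B$, with $B\le r$ fixed and $A<p$. So $A<0$ whenever $p\mid A$, and $\sigma\le-1/r$ after each extraction of roots.
* After each extraction of roots we thus have $D+1\ge\lfloor L/r\rfloor\ge3c+1$, and the length $D-2\beta$ is at least $c$. The initial length is also at least $c$, and differentiation does not decrease it, since $N\ge2\beta$.

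The sequence of triples $(\sigma,e,D)$ does not depend on the choices of $l$. Just after the $\nu$-th extraction of roots, take $w=1$ and raise to the power $p^\nu$. Letting the choices of $l$ vary, we get
$$\sum_{i\in I}a_i\,(u_i^\sigma b_i^2)^{p^\nu}z_i^l=0\qquad(0\le l<p^\nu).$$
For $p^\nu\ge m$, the Vandermonde determinant gives $a=0$. ∎

### A.4. Proof of Lemma 3.4.2

Assume that case 1 fails. For $s\ge0$, put
$$e_s=1+\sum_{j\in\mathbb Z,\ s<j\le d}2(j-1),$$
so that $e_s\le d^2$. We go through $\mathcal S$ in decreasing order. On reaching $s$, we assume inductively that for every $s'>s$:

* the $\kappa_{i,s'}$ vanish if $s'\notin\mathbb Z$;
* $\alpha_{s'}$ kills $b_0^{e_s}V_{s'N-e_s\beta}$ if $s'\in\mathbb Z$.

Put $L=N-e_s\beta$, so that $L\ge4rc\ge r(3c+1)$. Every $w\in b_0^{e_s}V_L$ satisfies the conditions of case 1 concerning $s'>s$. Since case 1 fails, $\mathcal R(a,s-1,0,L)$ holds with $a_i=\kappa_{i,s}b_0(z_i)^{e_s}$.

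If $s\notin\mathbb Z$, Lemma A.3.1 gives $\kappa_{i,s}=0$ for all $i\in I$. If $s\in\mathbb Z$, then $s<p$, and $s-1$ applications of Lemma A.1.2 give
$$\alpha_s(b_0^{e_s}b^{2s-2}w)=0\qquad\text{for all }w\in V_{sN-(e_s+2s-2)\beta}.$$
This is an identity in $k(Z)$, so it remains true with $b$ specialized to $b_0$. In both cases the induction continues. At its end we obtain case 2. ∎

## Appendix B. A bound for the Betti numbers

We prove Proposition 2.1.2. We use Deligne's weak Lefschetz theorem in the following form [Ka], [WZ]. For a sheaf $\mathcal G$ on $\mathbb A^j$ and a general affine hyperplane $H$, the Gysin map
$$H^{a-2}_c(H,\mathcal G)(-1)\to H^a_c(\mathbb A^j,\mathcal G)$$
is surjective for $a=j+1$ and bijective for $a>j+1$.

### B.1. Reduction to a general arrangement

Let $\mathcal T_j$ be the space of tuples $\mathbf t=(\ell_i,\ell_i')_{1\le i\le m}$ of affine-linear functions on $\mathbb A^j$. Let $\mathcal G_{\mathbf t}$ be the sheaf $\bigotimes_i\mathcal F_i(\ell_i/\ell_i')$, extended by zero across $\prod\ell_i'=0$.

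The open set $\{\prod\ell_i'\ne0\}$ of $\mathcal T_j\times\mathbb A^j$ is smooth over $\mathbb A^m$ and affine over $\mathcal T_j$. The complex $(\boxtimes_i\mathcal F_i)[m]$ is perverse, since the $\mathcal F_i$ have no finitely supported sections. By Artin's theorem, the complex on $\mathcal T_j$ with stalks $R\Gamma_c(\mathbb A^j,\mathcal G_{\mathbf t})$ lies in perverse degrees $\ge j+\dim\mathcal T_j$.

Its cohomology sheaves therefore vanish in degrees $<j$. The one in degree $j$ has no nonzero local section supported on a proper closed subset, so its stalks inject into its generic stalk. Denoting its generic rank by $B_j$, we get $\dim H_c^j(\mathbb A^j,\mathcal G_{\mathbf t})\le B_j$ for every $\mathbf t$.

The restriction of $K$ to any $j$-dimensional affine subspace of $V$ has the form $\mathcal G_{\mathbf t}$, with all $\ell_i'=1$. In particular $H_c^a(V,K)=0$ for $a<n$. Cutting by $n-j$ general hyperplanes gives
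$$\dim H_c^{2n-j}(V,K)\le B_j\qquad(0\le j\le n).$$

Let $\chi_j$ be the compactly supported Euler characteristic of $\mathcal G_{\mathbf t}$ for general $\mathbf t\in\mathcal T_j$, and put $\chi_{-1}=0$. A general $\mathbf t$ restricts on a general hyperplane to a general element of $\mathcal T_{j-1}$. By weak Lefschetz, $(-1)^j(\chi_j-\chi_{j-1})$ equals $B_j$ plus the dimension of the kernel of the Gysin map for $a=j+1$. Hence $B_j\le|\chi_j|+|\chi_{j-1}|$.

### B.2. The Euler characteristics

Extend $\mathcal F_i$ by zero to $\mathbb P^1$, and put $r_i=\operatorname{rk}\mathcal F_i$ and $c_i=\operatorname{cond}\mathcal F_i$. Then $\chi(\mathbb P^1,\mathcal F_i)=r_i-c_i$. Put $\Lambda_i=\{\ell_i=\ell_i'=0\}$ and $H_i=\{\ell_i'=0\}$. Outside $\bigcup\Lambda_i$, the sheaf $\mathcal G_{\mathbf t}$ is the tensor product of the pullbacks of the $\mathcal F_i$ by the maps $[\ell_i:\ell_i']$.

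Fix $i$ and a general $\mathbf t$. Let $\mathcal A$ be the direct image with compact supports, under $[\ell_i:\ell_i']$, of the product of the other factors. Moving $(\ell_i,\ell'_i)$ by a general $\varphi\in\mathrm{GL}_2$ keeps $\mathbf t$ general, and makes the singularities of $\mathcal A$ and $\varphi^*\mathcal F_i$ disjoint. The Grothendieck–Ogg–Shafarevich formula gives
$$\chi_j=\chi(\mathbb P^1,\mathcal A\otimes\varphi^*\mathcal F_i)=r_i\,\chi(\mathbb P^1,\mathcal A)+\operatorname{rk}(\mathcal A)\big(\chi(\mathbb P^1,\mathcal F_i)-2r_i\big),$$
where $\operatorname{rk}(\mathcal A)$ is the alternating sum of the generic ranks.

This argument applies to arbitrary virtual sheaves on $\mathbb P^1$. It shows that $\chi_j$ depends on each factor only through its rank and Euler characteristic. We may thus replace the $\mathcal F_i$, one at a time, by $r_i[\overline{\mathbb Q}_\ell]-(r_i+c_i)[\delta_\infty]$, where $\delta_\infty$ is the rank one skyscraper sheaf at $\infty$. This gives
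$$\chi_j=\int_{\mathbb A^j}\prod_{i=1}^m\big(r_i-(r_i+c_i)\mathbf 1_{H_i}+c_i\mathbf 1_{\Lambda_i}\big)\,d\chi_c.$$
An intersection of affine subspaces has Euler characteristic $0$ or $1$. Expanding the product, we find $|\chi_j|\le\prod_i(2r_i+2c_i)\le(2C)^m$. Together with B.1 and $n+1\le2^m$, this yields
$$\sum_a\dim H^a_c(V,K)\le2(n+1)(2C)^m\le2(4C)^m.\qquad∎$$
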